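\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Problem}[Definition]{Problem}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Hyperbolicity of Generic Hypersurface Sections]{Algebraic Hyperbolicity of Generic Hypersurfaces in Arbitrary Projective Varieties}
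\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider very general hypersurface sections of degree $d\geq \max\{n,50\}$ of an arbitrary complex projective variety of dimension $n$. We prove that such a section is hyperbolic, in the senses of Demailly and of Lang, exactly when it contains no line. The same holds for $d=n-1\geq 50$ if the variety is not a cone. This solves the Algebraic Kobayashi Problem for every embedded projective manifold of dimension greater than $50$ that is covered by lines: the optimal degree is the dimension of its Fano scheme of lines.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces in a projective variety become hyperbolic as their degree grows, and one would like to know the exact degree at which this happens. Two algebraic forms of hyperbolicity are in common use \cite{Dem97, Lan86}. A projective variety is \emph{Demailly hyperbolic} if, for some $\epsilon>0$, all of its integral curves $C$ satisfy $2g(C)-2\geq\epsilon\deg C$, where $g(C)$ denotes the geometric genus. It is \emph{Lang hyperbolic} if all of its positive-dimensional subvarieties are of general type. The following problem goes back to Kobayashi \cite{Kob70} for projective space, and is posed in this generality by Kwon and Seo \cite[Problem 1.3]{KS26}.

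\begin{Problem}[Algebraic Kobayashi Problem]\label{prob}
Given a polarized projective manifold $(X,\OO_X(1))$, find the least $d_0$ such that a very general member of $|\OO_X(d)|$ is Demailly hyperbolic, or Lang hyperbolic, for all $d\geq d_0$.
\end{Problem}

Lines are the obvious obstruction. Let $F_1(X)$ be the Fano scheme of lines of $X\subset\PP^N$, and write $X_F=X\cap\{F=0\}$ for a form $F$ of degree $d$. A line imposes $d+1$ conditions on $F$, so a general $X_F$ has no lines once $d\geq\dim F_1(X)$. We show that in a wide range of degrees there is no other obstruction, whatever the variety $X$ and its singularities may be.

\begin{Theorem}\label{thm-main}
Let $X\subset\PP^N$ be a projective variety of dimension $n\geq2$, and let $d\geq\max\{n-1,50\}$. If $d=n-1$, assume that $X$ is not a cone. For a very general form $F$ of degree $d$, the following are equivalent:
\begin{enumerate}
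\item $X_F$ is Demailly hyperbolic;
\item $X_F$ is Lang hyperbolic;
\item $X_F$ contains no line;
\item $d\geq\dim F_1(X)$.
\end{enumerate}
When they hold, every integral curve $C\subset X_F$ satisfies
\begin{equation}\label{eqn-genus}
2g(C)-2\geq\frac{\deg C}{4\deg X}.
\end{equation}
\end{Theorem}

The bound $n-1$ cannot be lowered, and the assumption on cones cannot be dropped (Proposition \ref{prop-sharp}). A variety covered by lines has $\dim F_1(X)\geq n-1$, so this range is just large enough to give the following answer to Problem \ref{prob}.

\begin{Corollary}\label{cor-lines}
Let $X\subset\PP^N$ be a projective manifold covered by lines. Suppose that $\dim F_1(X)\geq50$, as is always the case if $\dim X>50$. Then for every $d\geq1$, a very general member of $|\OO_X(d)|$ is Demailly hyperbolic if and only if it is Lang hyperbolic, if and only if $d\geq\dim F_1(X)$.
\end{Corollary}

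This is new even for homogeneous spaces. The next statement covers all but finitely many of the spaces left open in \cite[Remark 1.8]{KS26}, namely the symplectic Grassmannians in the stated range.

\begin{Corollary}\label{cor-homog}
Let $X$ be a rational homogeneous space of Picard number one, dimension $n$ and index $i$, with $n+i-3\geq50$. For the ample generator of its Picard group, $d_0=n+i-3$ for both notions of hyperbolicity.
\end{Corollary}

For $X=\PP^n$ with $n\geq5$, the answer $d_0=2n-2$ is the outcome of work of Clemens, Ein, Voisin, Pacienza, Clemens--Ran, Coskun--Riedl and Yeong \cite{Cle86, Ein88, Voi96, Pac04, CR04, CR19, Yeo25}. Lou and Zhao \cite{LZ26} recently treated $\PP^4$, and Seo \cite{Seo26} treated very general complete intersections in projective space. For homogeneous spaces, Mioranci \cite{Mio23} determined the Demailly threshold up to one. Kwon and Seo \cite{KS26}, extending a result of Abe, found both thresholds in Picard number one and dimension at least five when the space is attached to a long root. That condition says that the lines form a single orbit.

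All of these sharp results use a transitive group action on the ambient space. Without one, Ein \cite{Ein91} and Chiantini--Lopez--Ran \cite{CLR01} give sufficient conditions on $d$, but these do not locate the threshold. Our proof uses no symmetry of $X$. We do not expect the constant $50$ to be optimal. We do not treat polarizations that are not very ample, and if $\dim F_1(X)<\max\{n-1,50\}$ we obtain only an upper bound for $d_0$.

Section \ref{sec-prelim} bounds the anticanonical class of any subvariety of $X$ in terms of $\dim F_1(X)$. In Section \ref{sec-var} we apply the variational method of Clemens, Ein and Voisin, and study the Harder--Narasimhan filtrations of the Lazarsfeld bundles $M_1$ and $M_2$. The upshot is that a subvariety of $X_F$ either has positive canonical class or carries a line or conic of small height through its generic point. Associated lines are due to Voisin \cite{Voi96}. Their construction from the Harder--Narasimhan filtration of $M_1$ is due to Chen, Riedl and Yeong \cite{CRY22}, in the case of plane curves, and associated planes appear in \cite{LZ26}. In Section \ref{sec-small} we deal with the second alternative by running the variational argument again on a space of lines or conics.

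\section{Notation and preliminaries}\label{sec-prelim}

We work over $\CC$, and varieties are integral. We write $H$ for the hyperplane class and its pullbacks, $S_j=H^0(\PP^N,\OO(j))$, and $t_+=\max\{t,0\}$. The empty set has dimension $-1$. We will refer to the hypothesis
\begin{equation}\label{eqn-hyp}
d\geq\max\{50,\ n-1,\ \dim F_1(X)\},\quad\text{and $X$ is not a cone if $d=n-1$.}
\end{equation}

\subsection{Lines and conics}
The lines of $X$ through a fixed point form a family of dimension at most $n-1$, and equality forces $X$ to be a cone.

\begin{Proposition}\label{prop-lines}
Let $d\geq1$, and let $T\subset F_1(X)$ be a closed subvariety of dimension $t>d$ whose lines have no common point. Then every member of $|\OO_X(d)|$ contains a line.
\end{Proposition}

\begin{proof}
We first check that every hyperplane contains a line of $T$. Otherwise the codimension two subspaces $\ell^\perp$, for $\ell\in T$, sweep out an irreducible hypersurface $\Sigma$ in the dual projective space. As $t\geq2$, infinitely many of them pass through a general point of $\Sigma$. These lie in the tangent hyperplane at that point, so $\Sigma$ is a hyperplane. This means that the lines have a common point, a contradiction.

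Let $U$ be the tautological rank two subbundle on the Grassmannian and let $c_i=c_i(U^\vee)$. Monomials in $c_1,c_2$ of degree $t$ are nonnegative on $T$, and we have just shown that $c_1^{t-2}c_2\cdot T>0$. The splitting principle gives
\[
c_{d+1}(\Sym^dU^\vee)=d^2c_2\prod_{0<j<d/2}\bigl(j(d-j)c_1^2+(d-2j)^2c_2\bigr)
\]
for odd $d$, with an extra factor $dc_1/2$ for even $d$. Hence $c_1^{t-d-1}c_{d+1}(\Sym^dU^\vee)\cdot T>0$, and every section of $\Sym^dU^\vee|_T$ has a zero.
\end{proof}

\begin{Proposition}\label{prop-conics}
If \eqref{eqn-hyp} holds, then a general $X_F$ contains neither a line nor a smooth conic.
\end{Proposition}

\begin{proof}
Lines impose $d+1$ conditions on $F$ and conics impose $2d+1$. So it suffices to rule out a closed subvariety $T\subset\overline M_{0,0}(\PP^N,2)$ of dimension at least $2d+1$ whose general point is a smooth conic in $X$. Since $2d+1\geq2n-1$, such a $T$ contains a one-parameter family of conics through two fixed points. By bend-and-break, $T$ meets the boundary divisor. This divisor is $\mathbb Q$-Cartier, because the moduli space has finite quotient singularities. We obtain a family of dimension at least $2d$ of pairs of lines in $X$ glued at a common point.

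Pairs of equal lines account for at most $d+1$ dimensions. Therefore $F_1(X)$ has components $T_1,T_2$, possibly equal and both of dimension $d$, such that each line of $T_1$ meets each line of $T_2$. Fix distinct $\ell,\ell'\in T_1$. The lines joining a point of $\ell$ to a different point of $\ell'$ depend on at most two parameters, so all lines of $T_2$ pass through $\ell\cap\ell'$. Then $d=n-1$ and $X$ is a cone, contrary to \eqref{eqn-hyp}.
\end{proof}

\subsection{Specialization}\label{sec-strata}
Consider a family of closed subschemes of $X$ over a projective space $B$, and the locus of integral subschemes in its relative Hilbert scheme. By generic smoothness, this locus is a countable union of smooth irreducible locally closed \emph{strata}, over each of which the universal family has a simultaneous resolution. The degree is constant on a stratum. So are the plurigenera, since they are constant in smooth projective families \cite{Siu02}. Every subvariety of a very general fiber belongs to a stratum that dominates $B$.

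\begin{Proposition}\label{prop-special}
If one fiber of the family is Lang hyperbolic and all its integral curves satisfy $2g-2\geq\epsilon\deg$, where $\epsilon>0$, then a very general fiber has the same two properties.
\end{Proposition}

\begin{proof}
The closure of a dominating stratum surjects onto $B$. So there is a flat family over a smooth curve whose general members belong to the stratum, and whose special member lies in the given fiber. Resolve its total space. Some component of the new special fiber is generically finite over a subvariety of the given fiber, and hence is of general type. For a projective morphism with connected fibers from a manifold to a smooth curve, the plurigenera of a resolution of any component of a fiber are at most those of the general fiber \cite{Tak07}. Thus the members of the stratum are of general type.

For a stratum of curves of geometric genus $g$, take instead the limit as a stable map. If $g_1,\dots,g_s$ are the geometric genera of its noncontracted components, then $2g-2\geq\sum(2g_i-2)$. The inequality now follows from the Riemann--Hurwitz formula.
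\end{proof}

\subsection{Varieties with few lines}
The subvarieties that we study may sweep out an arbitrary, possibly singular, subvariety of $X$. The next result controls its canonical class. The proof is a version of the bend-and-break argument of Miyaoka and Mori \cite{MM86}. See \cite{JLR26} for general results linking such thresholds to families of rational curves.

\begin{Proposition}\label{prop-fujita}
Let $Z\subset\PP^N$ be a variety of dimension $z\geq1$, and let $\rho:\widetilde Z\to Z$ be a resolution. Let $r\geq-1$ be the dimension of the family of lines in $Z$ through a general point. Then $K_{\widetilde Z}+\frac12(z+r+3)H$ is pseudoeffective.
\end{Proposition}

\begin{proof}
Choose a dense open $Z^\circ\subset Z$ over which $\rho$ is an isomorphism, such that the lines through each of its points form a family of dimension at most $r$. A divisor is pseudoeffective if it is nonnegative on all covering families of curves \cite{BDPP}. So let $f:C\to\widetilde Z$ be a nonconstant map from a smooth projective curve of genus $g$ with image meeting $Z^\circ$, and put $e=\deg f^*H$ and $\kappa=-\deg f^*K_{\widetilde Z}$. We must show that $2\kappa\leq(z+r+3)e$.

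By spreading out we may work over an algebraically closed field of positive characteristic; the condition on lines persists by semicontinuity of fiber dimension. Composing with Frobenius scales $e$ and $\kappa$ by the same factor and does not change $g$. It is therefore enough to prove that
\begin{equation}\label{eqn-bb}
\kappa-(z+1)g\leq k(z+r+3),\qquad\text{where } k=\lfloor e/2\rfloor+1.
\end{equation}

Let $\vV\subset H^0(C,f^*H)^{N+1}$ be the closed cone of tuples satisfying the equations of $Z$, and let $u_0\in\vV$ define $\rho f$. The space of maps $C\to\widetilde Z$ has dimension at least $\kappa+z(1-g)$ at $f$, and fixing the pullback of $H$ costs at most $g$ dimensions. Hence $\dim_{u_0}\vV\geq\kappa-(z+1)g$.

Choose distinct points $c_1,\dots,c_k\in C$ mapping into $Z^\circ$. At each of them fix a local parameter $t_i$ and a trivialization of $f^*H$, and put $x_i=u_0(c_i)$. The locus of $u\in\vV$ such that $u(c_i)$ is a multiple of $x_i$ for all $i$ has a component $\vV_1$ through $u_0$ of dimension at least $\dim_{u_0}\vV-kz$. This component is again a cone. On it we expand
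\[
u=s_ix_i+t_iv_i+t_i^2w_i(t_i),
\]
where the scalar $s_i$, the vector $v_i$ and the coefficients of $w_i$ are linear in $u$. Let $G$ be a form vanishing on $Z$. Substituting $t_i=s_i\tau$ into $G(u)=0$ gives
\[
G\bigl(x_i+\tau v_i+s_i\tau^2w_i(s_i\tau)\bigr)=0
\]
where $s_i\neq0$, and hence on all of $\vV_1$.

On $\vV_2=\vV_1\cap\{s_1=\dots=s_k=0\}$ we thus have $G(x_i+\tau v_i)=0$. So $v_i$ lies in the affine cone over the union of the point $[x_i]$ and the lines of $Z$ through it, which has dimension at most $r+2$. The fiber over $0$ of the map $(v_1,\dots,v_k)$ on $\vV_2$ is $\{0\}$, because $2k>e$. It follows that $\dim\vV_1-k\leq\dim_0\vV_2\leq k(r+2)$, which proves \eqref{eqn-bb}.
\end{proof}

\section{A variational estimate}\label{sec-var}

This section and the next prove the following statement, to which Theorem \ref{thm-main} will be reduced by projection.

\begin{Theorem}\label{thm-small}
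Assume \eqref{eqn-hyp} and $N\leq2n+1$. Then a very general $X_F$ is Lang hyperbolic, and its integral curves satisfy \eqref{eqn-genus}.
\end{Theorem}

We keep these assumptions until that theorem is proved. They imply
\begin{equation}\label{eqn-nN}
n\leq d+1,\qquad N\leq2d+3.
\end{equation}

\subsection{Setup}\label{sec-setup}
Let $B$ be the projective space of forms of degree $d$. For the family of the $X_F$, fix a stratum as in \S\ref{sec-strata} that dominates $B$ and parametrizes varieties of dimension $y\geq1$. Restrict the universal family to a subvariety of the stratum that is dominant and generically finite over $B$. A suitable smooth projective model $\yY$ of the total space has morphisms
\[
x:\yY\to X,\qquad F:\yY\to B
\]
such that $F(x)=0$ and $(x,F)$ is generically finite onto its image. Let $Y$ be a connected component of a very general fiber of $F$. It is birational to a member of the stratum. To prove Theorem \ref{thm-small}, it suffices to show that $K_Y-H/(4\deg X)$ is pseudoeffective.

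Let $\alpha\in N_1(Y)_{\mathbb R}$ be a nonzero class that is movable, that is, nonnegative on effective divisors. Since $H$ is big on $Y$, we may normalize so that $H\cdot\alpha=1$. There are only countably many numerical classes of effective divisors on $\yY$, and $Y$ is very general, so $\alpha$ is movable on $\yY$ as well. All degrees and slopes below are taken with respect to $\alpha$. As $K_\yY|_Y=K_Y$, our goal is
\begin{equation}\label{eqn-goal}
\deg K_\yY\geq\frac1{4\deg X}.
\end{equation}

A \emph{bundle} will mean a vector bundle defined outside a subset of $\yY$ of codimension at least two, and we enlarge that subset freely. With this convention, bundles pull back under rational maps to projective varieties. Subbundles correspond to subspaces of the generic fiber, which is a vector space over $\KK=\CC(\yY)$. By the image of a map of bundles we mean the saturated image, and by its cokernel the quotient by this subbundle. We view $x$ as a $\KK$-point of $\PP^N$, and $F$ as a line subbundle of $S_d\otimes\OO_\yY$. Note that $\deg F=0$.

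Harder--Narasimhan filtrations exist for movable classes, and tensor products of semistable bundles are semistable \cite{GKP16}. A bundle $E$ therefore has $\rk E$ \emph{slopes} $\mu_i(E)$, those of its Harder--Narasimhan factors repeated according to rank. The slopes of tensor products and symmetric powers are the corresponding sums of slopes. A globally generated bundle $E$ has nonnegative slopes, so its slopes and the degrees of its subsheaves are at most $\deg E$. Dually, if $E$ is a subbundle of a trivial bundle, then its slopes and the degrees of its quotients are at least $\deg E$.

\begin{Definition}
For $\eta\geq0$, put
\[
\nu_\eta(E)=\sum_i\bigl(-\mu_i(E)-\eta\bigr)_+=\max_Q\,(-\deg Q-\eta\rk Q),
\]
where $Q$ runs over the quotient bundles of $E$, including $0$.
\end{Definition}

If $E'\to E$ is any map of bundles, with cokernel $E''$, then
\begin{equation}\label{eqn-subadd}
\nu_\eta(E)\leq\nu_\eta(E')+\nu_\eta(E'').
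\end{equation}
Indeed, let $Q$ be a quotient of $E$ and let $Q'$ be the image of $E'$ in $Q$. Then $Q/Q'$ is a quotient of $E''$, while $Q'$ contains a quotient of $E'$ of the same rank and no larger degree.

We will use the variational argument of \cite{Cle86, Ein88, Voi96} on several different parameter spaces, so we state it abstractly.

\begin{Proposition}\label{prop-adj}
Let $P$ be a projective manifold and $E\subset S_d\otimes\OO_P$ a subbundle of corank $c$. Let $\varphi:\yY\dashrightarrow P$ be a rational map such that $F\subset\varphi^*E$ and $(\varphi,F)$ is generically finite onto its image. Let $\tT\subset\varphi^*T_P$ be the image of $d\varphi$, of rank $t=\dim\varphi(\yY)$. Then for every $\eta\geq0$,
\[
\deg K_\yY\geq-\deg\varphi^*E-\deg\tT-\eta(t-c-1)-\nu_\eta(\varphi^*E).
\]
\end{Proposition}

\begin{proof}
The kernel $R$ of $d\varphi$ has rank $\dim B+y-t$, and $-\deg K_\yY\leq\deg R+\deg\tT$. The pair $(\varphi,F)$ maps $\yY$ to the bundle of lines in $E$, with generically injective differential. Hence $R$ injects into $\Hom(F,\varphi^*E/F)$. Since $\deg F=0$, taking the cokernel gives a quotient $Q$ of $\varphi^*E$ with $\deg R\leq\deg\varphi^*E-\deg Q$. Its rank is $t-y-c\leq t-c-1$, and $\deg Q\geq-\eta\rk Q-\nu_\eta(\varphi^*E)$ by definition.
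\end{proof}

\subsection{Lazarsfeld bundles and heights}
Let $M_j\subset S_j\otimes\OO_\yY$ be the bundle of forms vanishing at $x$. It has degree $-j$. It is a quotient of $M_1\otimes S_{j-1}$, so its slopes are at least $-1$.

Let $\Gamma\subset\PP^N_\KK$ be a linear subspace or a smooth conic that is defined over $\KK$ and contains $x$. Write $I_j^\Gamma\subset M_j$ for the subbundle of forms vanishing on $\Gamma$, and put
\[
S_j^\Gamma=(S_j\otimes\OO_\yY)/I_j^\Gamma,\qquad M_j^\Gamma=M_j/I_j^\Gamma.
\]
If $\Gamma$ is linear, then $S_j^\Gamma=\Sym^jS_1^\Gamma$, and $I_j^\Gamma$ is a quotient of $I_1^\Gamma\otimes S_{j-1}$.

The \emph{height} of a line $\Gamma$ is $h=\deg S_1^\Gamma\geq0$. In this case $\deg S_j^\Gamma=\binom{j+1}2h$, and the slopes of $I_d^\Gamma$ are at least $\deg I_1^\Gamma=-h$.

For a smooth conic $\Gamma$, let $\Pi$ be its plane and let $q\subset M_2^\Pi$ be the line subbundle spanned by its equation. We put
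\[
\lambda=\deg S_1^\Pi,\qquad\gamma=-\deg q,\qquad\theta=\max\{\lambda,\gamma\},
\]
and define the \emph{height} of $\Gamma$ to be $h=2\lambda+\gamma$. From $S_j^\Gamma=S_j^\Pi/(q\otimes S_{j-2}^\Pi)$ we compute
\begin{equation}\label{eqn-conicdeg}
\deg S_j^\Gamma=\binom j2h+j\lambda.
\end{equation}
The discriminant is a nonzero map $q^{\otimes3}\to(\det S_1^\Pi)^{\otimes2}$, so $2\lambda+3\gamma\geq0$. This gives
\begin{equation}\label{eqn-theta}
0\leq\lambda\leq\tfrac34h,\qquad\tfrac13h\leq\theta\leq h.
\end{equation}
Finally, $I_d^\Gamma$ is an extension of $q\otimes S_{d-2}^\Pi$ by $I_d^\Pi$, so its slopes are at least $-\theta$.

The next lemma is a form of B\'ezout's theorem. For lines it is the scroll inequality of Coskun and Riedl \cite{CR19}.

\begin{Lemma}\label{lem-bezout}
Let $\Gamma$ be a line or smooth conic through $x$, of height $h$. If some line subbundle $G\subset M_k$ of degree $0$ is not contained in $I_k^\Gamma$, then $h\geq1/k$.
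\end{Lemma}

\begin{proof}
For $j\geq k$, multiplication gives an injection $G\otimes S_{j-k}^\Gamma\to M_j^\Gamma$. Its cokernel is a quotient of $M_j$ of rank at most $2k$, and so has degree at least $-2k$. Therefore
\[
-2k\leq\deg S_j^\Gamma-j-\deg S_{j-k}^\Gamma=(kh-1)j+O(1).
\]
Now let $j\to\infty$.
\end{proof}

A large height limits the negativity of $M_d^\Gamma$, as the following two lemmas show.

\begin{Lemma}\label{lem-line}
If $\Gamma$ is a line through $x$ of height $h>0$, and $0\leq\eta\leq1$, then $\nu_\eta(M_d^\Gamma)\leq(1-\eta)^2/(2h)$.
\end{Lemma}

\begin{proof}
We have $M_d^\Gamma=M_1^\Gamma\otimes\Sym^{d-1}S_1^\Gamma$ and $\deg M_1^\Gamma=h-1$. If $s$ and $h-s$ are the slopes of $S_1^\Gamma$, then $0\leq s\leq h$ and
\[
\nu_\eta(M_d^\Gamma)=\sum_{j=0}^{d-1}\bigl(1-\eta-h-js-(d-1-j)(h-s)\bigr)_+.
\]
This expression is convex in $s$. At both $s=0$ and $s=h$ it equals $\sum_{j=1}^d(1-\eta-jh)_+$, which is at most $(1-\eta)^2/(2h)$.
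\end{proof}

\begin{Lemma}\label{lem-conic}
Let $\Gamma\subset\Pi$ be a smooth conic through $x$ of height $h$, and let $-a$ be the smallest slope of $M_1^\Pi$. Then $a\leq(1+\theta)/2$, and for every $\eta\geq0$,
\[
\nu_\eta(M_d^\Gamma)\leq2\sum_{j=0}^{d-1}(a-\eta-\sigma_j)_+,\qquad\text{where }\sigma_j=\frac{j(j-1)}{4j+2}\,h.
\]
\end{Lemma}

\begin{proof}
If $M_1^\Pi$ is semistable, then $a=(1-\lambda)/2\leq1/2$. If not, its destabilizing quotient is $M_1^\ell$ for a line $\ell\subset\Pi$ through $x$ of height $1-a$. The slopes of $M_2^\ell=M_1^\ell\otimes S_1^\ell$ are at most $1-2a$, and $q\to M_2^\ell$ is nonzero. Hence $2a-1\leq\gamma\leq\theta$.

For $0\leq j\leq d-1$, let $E_j$ be the maximal destabilizing subbundle of $S_j^\Gamma$. As $S_j^\Gamma$ has rank $2j+1$, equation \eqref{eqn-conicdeg} shows that $E_j$ has slope at least $\sigma_j$. Consider the multiplication map
\[
E_j\otimes M_1^\Pi\otimes S_{d-1-j}\longrightarrow M_d^\Gamma.
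\]
The slopes of its source are at least $\sigma_j-a$. Because $\Gamma$ is integral, its rank is at least $\rk M_{d-j}^\Gamma=2d-2j$. So at most $2j$ of the $2d$ slopes of $M_d^\Gamma$ are less than $\sigma_j-a$. If we list the slopes in increasing order, those in positions $2j+1$ and $2j+2$ are thus at least $\sigma_j-a$. Summing over $j$ gives the bound.
\end{proof}

\subsection{Instability and associated curves}
We now show that $M_d$ can be very negative only in the presence of a line or conic of small height. The cutoff $3/7$ matters because it is less than $1/2$.

\begin{Proposition}\label{prop-dich}
Suppose that every line and smooth conic through $x$, defined over $\KK$, has height at least $1/8$. Then $\nu_{3/7}(M_d)\leq12/7$.
\end{Proposition}

\begin{proof}
Write $\nu=\nu_{3/7}$. The step of the Harder--Narasimhan filtration of $M_1$ that collects the slopes $\geq-3/7$ equals $I_1^\Pi$ for a linear space $\Pi$ through $x$. The slopes of $I_d^\Pi$ are then at least $-3/7$, so $\nu(M_d)\leq\nu(M_d^\Pi)$ by \eqref{eqn-subadd}. The bundle $M_1^\Pi$ has rank $\dim\Pi$, degree at least $-1$, and all slopes less than $-3/7$. Hence $\dim\Pi\leq2$. If $\Pi$ is a point, then $M_d^\Pi=0$. If it is a line, Lemma \ref{lem-line} gives $\nu(M_d^\Pi)\leq64/49<12/7$.

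So assume that $\Pi$ is a plane. Let $-a\leq-b<-3/7$ be the slopes of $M_1^\Pi$, and let $\lambda=\deg S_1^\Pi=1-a-b$. Then $0\leq\lambda<1/7$ and $a<4/7$. The bundle $M_2^\Pi$ has rank $5$ and degree $4\lambda-2$. Its maximal destabilizing subbundle $W$ therefore has slope
\begin{equation}\label{eqn-W}
\mu(W)\geq\frac{4\lambda-2}5>\lambda-\frac37>\lambda-b.
\end{equation}
In particular $\mu(W)>-3/7$. So $\nu(M_d^\Pi)\leq\nu(R)$, where $R$ is the cokernel of $W\otimes S_{d-2}\to M_d^\Pi$.

We claim that the quadrics in $W$ have no common linear factor over $\KK$. Suppose that they do, and let $m\subset S_1^\Pi$ be the line subbundle spanned by the factor. If it vanishes at $x$, then $\deg m\leq-b$ and $W\subset m\otimes S_1^\Pi$. If it does not, then $\deg m\leq\lambda$ and $W\subset m\otimes M_1^\Pi$. In both cases $\mu(W)\leq\lambda-b$, against \eqref{eqn-W}. Two possibilities remain.

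First suppose that $W$ contains coprime quadrics $q_1,q_2$ over $\KK$. A general $l\in S_1$ is nonzero at their finitely many common zeros in $\Pi$, one of which is $x$. The complete intersection ideal $(q_1,q_2,l)$ contains all forms on $\Pi$ of degree at least $3$. Thus any form $G$ of degree $d$ on $\Pi$ is congruent to $l^{d-2}G'$ modulo $(q_1,q_2)$ for some quadric $G'$, and $G(x)=0$ implies $G'(x)=0$. So multiplication by $l^{d-2}$ is a generically surjective map $M_2\to R$, and
\[
\nu(R)\leq\nu(M_2)\leq2-\tfrac37<\tfrac{12}7.
\]

Otherwise $W$ is spanned by a single quadric that is irreducible over $\KK$. If the conic $\Gamma$ that it defines were singular, then $\Gamma$ would be a pair of conjugate lines, and the $\KK$-point $x$ would be their intersection. We would then have $W\subset\Sym^2M_1^\Pi$ and $\mu(W)\leq-2b$, against \eqref{eqn-W}. So $\Gamma$ is smooth, $R=M_d^\Gamma$, and $\Gamma$ has height $h\geq1/8$. In Lemma \ref{lem-conic} we have $a-3/7<1/7$, while $\sigma_j\geq\sigma_6\geq15/104>1/7$ for $j\geq6$. At most six terms of the sum are nonzero, and $\nu(R)\leq2\cdot6\cdot\frac17$.
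\end{proof}

\begin{Corollary}\label{cor-large}
Under the hypothesis of Proposition \ref{prop-dich}, $\deg K_\yY\geq2/7$.
\end{Corollary}

\begin{proof}
Let $Z=x(\yY)$, and let $z$ and $r$ be as in Proposition \ref{prop-fujita}. If $r\geq0$, then $z-1+r\leq\dim F_1(X)\leq d$. If $r=-1$, then $z+r\leq d$ by \eqref{eqn-nN}. Either way, $K_{\widetilde Z}+(d/2+2)H$ is pseudoeffective.

Apply Proposition \ref{prop-adj} to the dominant map $\varphi:\yY\dashrightarrow\widetilde Z$, with $E$ the bundle of forms vanishing at the image point in $Z$. Here $\varphi^*E=M_d$, $c=1$, $t=z\leq d+1$, and $\deg\tT=-\deg\varphi^*K_{\widetilde Z}\leq d/2+2$. With $\eta=3/7$ we obtain
\[
\deg K_\yY\geq d-\Bigl(\frac d2+2\Bigr)-\frac37(d-1)-\frac{12}7=\frac{d-46}{14}\geq\frac27.\qedhere
\]
\end{proof}

\section{Curves of small height}\label{sec-small}

It remains to prove \eqref{eqn-goal} when $x$ lies on a line or smooth conic $\Gamma$ of height $h<1/8$. We apply Proposition \ref{prop-adj} to a map that records $\Gamma$. The target is now larger, but each of its extra dimensions costs only a multiple of $h$.

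\subsection{Variation on spaces of lines and conics}
We need one observation about conics. The bundle $S_2^\Gamma$ is globally generated, of rank $5$ and degree $h+2\lambda$. By \eqref{eqn-theta}, every subsheaf $\mathcal A\subset\Hom(q,S_2^\Gamma)$ therefore satisfies
\begin{equation}\label{eqn-rel}
\deg\mathcal A\leq h+2\lambda+5\gamma_+\leq6h.
\end{equation}

\begin{Proposition}\label{prop-inside}
If $F$ vanishes on a line or smooth conic $\Gamma$ through $x$, then $\deg K_\yY\geq1/\deg X$.
\end{Proposition}

\begin{proof}
Since $\yY$ dominates $B$, Proposition \ref{prop-conics} shows that $\Gamma\not\subset X_\KK$. The variety $X$ is cut out set-theoretically by forms of degree $\deg X$, so Lemma \ref{lem-bezout} gives $h\geq1/\deg X$.

Let $P$ be the Hilbert scheme of lines or of conics in $\PP^N$, let $E$ be the bundle of forms vanishing on the curve, and let $\varphi$ be the map defined by $\Gamma$. Because $\Gamma\cap X_\KK$ is finite and contains $x$, the map $(\varphi,F)$ is generically finite onto its image. The bundle $\varphi^*E=I_d^\Gamma$ has degree at most $-\binom d2h$ and slopes at least $-h$, and $t\leq\dim P\leq3N-1$.

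For lines, $\varphi^*T_P$ is globally generated of degree $(N+1)h$. For conics, $P$ is a projective bundle over the Grassmannian of planes, and $\varphi^*T_P$ is an extension of a globally generated bundle of degree $(N+1)\lambda$ by $\Hom(q,S_2^\Gamma)$. In both cases $\deg\tT\leq(N+7)h$. Proposition \ref{prop-adj} with $\eta=h$ gives
\[
\deg K_\yY\geq\Bigl(\binom d2-4N-6\Bigr)h\geq\Bigl(\binom d2-8d-18\Bigr)h\geq h.\qedhere
\]
\end{proof}

\begin{Proposition}\label{prop-outside}
If $F$ does not vanish on a line or smooth conic $\Gamma$ through $x$ of height $h<1/8$, then $\deg K_\yY\geq1$.
\end{Proposition}

\begin{proof}
Lemma \ref{lem-bezout}, applied to $F$, gives $h\geq1/d$. This time $\varphi$ will record the pair $(x,\Gamma)$, and $E$ will be the bundle of forms vanishing at the marked point. Thus $\varphi^*E=M_d$ and $c=1$.

Suppose that $\Gamma$ is a line, and let $P$ be the flag variety of pointed lines. Then $\varphi^*T_P$ is globally generated of degree $2+Nh$. Since $x$ takes values in $X$, we have $t\leq n+N-1\leq3d+3$. By \eqref{eqn-subadd} and Lemma \ref{lem-line}, $\nu_h(M_d)\leq\nu_h(M_d^\Gamma)\leq1/(2h)$. Proposition \ref{prop-adj} with $\eta=h$ now yields
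\[
\deg K_\yY\geq d-2-(5d+4)h-\frac1{2h}.
\]
The right side is concave in $h$. Its values at $h=1/d$ and $h=1/8$ are $\frac d2-7-\frac4d$ and $\frac{3d}8-\frac{13}2$, and both exceed $1$.

Suppose that $\Gamma$ is a conic, and let $P$ parametrize triples consisting of a plane, a conic in it, and a point of the conic. This is a $\PP^4$-bundle over the flag variety of pointed planes. So $\varphi^*T_P$ is an extension of a globally generated bundle of degree $3+N\lambda$ by $\Hom(q,M_2^\Gamma)$, and \eqref{eqn-rel} gives $\deg\tT\leq3+N\lambda+6h$. We also have $t\leq n+2(N-2)+4\leq5d+7$. Next,
\[
N\lambda+(5d+5)\theta\leq\Bigl(\frac{21d}4+6\Bigr)h.
\]
Indeed, the left side is at most $(5d+5)h$ if $\theta=\gamma$, and at most $(7d+8)\lambda\leq\frac34(7d+8)h$ if $\theta=\lambda$. As $\nu_\theta(I_d^\Gamma)=0$, Proposition \ref{prop-adj} with $\eta=\theta$ gives
\begin{equation}\label{eqn-conicK}
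\deg K_\yY\geq d-3-\Bigl(\frac{21d}4+12\Bigr)h-\nu_\theta(M_d^\Gamma).
\end{equation}
In Lemma \ref{lem-conic} we have $a-\theta\leq\frac12-\frac h6$ by \eqref{eqn-theta}, and $\sigma_j\geq(2j-3)h/8$. Hence
\begin{equation}\label{eqn-conicnu}
\nu_\theta(M_d^\Gamma)\leq\sum_{j=0}^{d-1}\Bigl(1-\frac{(j-1)h}2\Bigr)_+.
\end{equation}

If $1/d\leq h\leq2/d$, all terms in \eqref{eqn-conicnu} are positive, and their sum is $d-d(d-3)h/4$. Then \eqref{eqn-conicK} becomes
\[
\deg K_\yY\geq\frac{d^2-24d-48}4\,h-3\geq\frac{d-25}4-3>1.
\]
If $2/d\leq h<1/8$, we keep the terms $j=0,1$ of \eqref{eqn-conicnu} and bound the others by an integral. This gives $\nu_\theta(M_d^\Gamma)\leq2+h+1/h$, so
\[
\deg K_\yY\geq d-5-\Bigl(\frac{21d}4+13\Bigr)h-\frac1h.
\]
Again the right side is concave. Its values at $h=2/d$ and $h=1/8$ are $\frac{d-31}2-\frac{26}d$ and $\frac{11d}{32}-\frac{117}8$, and both exceed $1$ for $d\geq50$.
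\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small}]
For each $\yY$ and $\alpha$ as in \S\ref{sec-setup}, one of Corollary \ref{cor-large}, Proposition \ref{prop-inside} and Proposition \ref{prop-outside} applies, and each of them implies \eqref{eqn-goal}. So $K_Y-H/(4\deg X)$ is pseudoeffective. Thus $K_Y$ is big, and \eqref{eqn-genus} holds if $Y$ is a curve. These conclusions pass to all members of every dominating stratum, and hence to all positive-dimensional subvarieties of a very general $X_F$.
\end{proof}

\subsection{The hyperbolicity threshold}
We now allow $N$ to be arbitrary and prove the results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Each of (1) and (2) implies (3). If $\dim F_1(X)>d$, then $F_1(X)$ has a component of dimension at least $d+1\geq n$. Its lines have no common point, so $X_F$ contains a line by Proposition \ref{prop-lines}. Thus (3) implies (4).

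Assume (4), so that \eqref{eqn-hyp} holds. If $N\leq2n+1$, apply Theorem \ref{thm-small}. Otherwise, projection from a linear space disjoint from the secant variety gives an injective morphism $\pi:X\to\PP^{2n+1}$. It maps every subvariety birationally onto a subvariety of the same degree. In particular it induces a bijective morphism from the variety of lines of $X$ to that of $X'=\pi(X)$, and $X'$ is a cone only if $X$ is. So $X'$ satisfies \eqref{eqn-hyp}, and Theorem \ref{thm-small} applies to $X'_G$ for a very general $G$ of degree $d$. It follows that $X_{G\circ\pi}$ is Lang hyperbolic and that its curves satisfy \eqref{eqn-genus}. By Proposition \ref{prop-special}, the same is true of a very general $X_F$.
\end{proof}

\begin{Proposition}\label{prop-sharp}
Let $n\geq3$. In each of the following cases $d\geq\dim F_1(X)$, but a general $X_F$ contains a smooth conic:
\begin{enumerate}
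\item $X$ is the second Veronese embedding of $\PP^n$, and $d\leq n-2$;
\item $X$ is the cone over the second Veronese embedding of $\PP^{n-1}$, and $d=n-1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
In (1), $X$ has no lines. The section $X_F$ is a hypersurface of degree $2d<2n-2$ in $\PP^n$. By Proposition \ref{prop-lines} it contains a line of $\PP^n$, which is a conic in $X$.

In (2), the only lines are the rulings, so $\dim F_1(X)=d$. Write $X=\PP(1,\dots,1,2)$ with coordinates $x_0,\dots,x_d,w$, so that sections are cut out by forms of weighted degree $2d$. A line $\ell\subset\PP^d$ and a section $w\in H^0(\OO_\ell(2))$ define a conic in $X$. These conics depend on $2d+1$ parameters and each imposes $2d+1$ conditions. The incidence variety of conics and forms is thus irreducible, of the same dimension as the space of forms, and it suffices to find an isolated point in one fiber. Take the conic $x_2=\dots=x_d=w=0$ and the form
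\[
wx_0^{2d-2}+\sum_{i=2}^dx_i\,x_0^{2d-2i}x_1^{2i-1}.
\]
A nearby conic is given by expressing $w$ as a quadratic form, and each $x_i$ with $i\geq2$ as a linear form, in $x_0,x_1$. After this substitution the summands involve disjoint sets of monomials. So no other nearby conic lies on the hypersurface.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor-lines} and \ref{cor-homog}]
Let $X$ be as in Corollary \ref{cor-lines} and let $n=\dim X$. Since $X$ is covered by lines, $\dim F_1(X)\geq n-1$. A smooth cone is a linear space, for which $\dim F_1(X)=2n-2\geq n$. Hence every $d\geq\dim F_1(X)$ satisfies \eqref{eqn-hyp}. For such $d$, Theorem \ref{thm-main} provides a member of $|\OO_X(d)|$ that is hyperbolic in both senses, and Proposition \ref{prop-special} extends this to a very general member. Conversely, a component of $F_1(X)$ of largest dimension has no common point: either its dimension is at least $n$, or it is $n-1$ and $X$ is not a cone. So for $d<\dim F_1(X)$ every member of $|\OO_X(d)|$ contains a line, by Proposition \ref{prop-lines}.

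For $X$ as in Corollary \ref{cor-homog}, the ample generator is very ample, $X$ is covered by lines, and $\dim F_1(X)=n+i-3$ (see \cite[\S\S1--2]{KS26}). So Corollary \ref{cor-lines} applies.
\end{proof}

\end{document}
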